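\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\eps{\varepsilon}
\def\MA{Monge-Amp\`ere }
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\title[The exponent in global $W^{2,1+\eps}$ estimates]{On the exponent in global $W^{2,1+\eps}$ estimates for the Monge-Amp\`ere equation with natural boundary condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Solutions to $1/\Lambda\le\det D^2u\le\Lambda$ with the natural boundary condition on arbitrary bounded convex domains are shown to be in $W^{2,1+\eps}$ up to the boundary for $\eps<c_0/(\Lambda-1)$, where $c_0$ is an absolute constant. This is optimal up to the value of $c_0$. The exact threshold is $2/(\Lambda-1)$ in the interior in every dimension, and up to the boundary in the plane when $\Lambda$ is large.
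\end{abstract}

\maketitle

\section{Introduction}
Fix $d\ge2$, $\Lambda>1$, and bounded convex domains $\Omega,\Omega^*\subset\R^d$. We consider convex Alexandrov solutions to
\begin{equation}\label{BVP}
\begin{cases}\det(D^2u)=f &\text{ in $\Omega$,}\\
\nabla u(\Omega)=\Omega^*,&
\end{cases}
\qquad\text{where }\ \frac1\Lambda\le f\le\Lambda.
\end{equation}
By Brenier's theorem \cite{B}, this problem describes the optimal transport between two densities on $\Omega$ and $\Omega^*$ that are bounded above and below. General bounds $\lambda_1\le f\le\lambda_2$ reduce by scaling to $\Lambda=\sqrt{\lambda_2/\lambda_1}$.

For continuous densities, the Sobolev regularity of $u$ is now understood. Interior $W^{2,p}$ estimates for all finite $p$ are due to Caffarelli \cite{C1}. They were carried to the boundary by Chen-Liu-Wang \cite{CLW} for $C^{1,1}$ domains, and by Savin-Yu \cite{SY1} for planar convex domains with constant densities. General convex domains were treated by Collins-Tong \cite{CT} for Dini continuous densities, and by Chen-Li-Wang \cite{CLiW} for continuous ones.

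For measurable $f$, Caffarelli \cite{C2} obtained a global $C^{1,\alpha}$ estimate with some small $\alpha$. The interior $W^{2,1}$ estimate of De Philippis-Figalli \cite{DF} was strengthened to $W^{2,1+\eps}$ by De Philippis-Figalli-Savin \cite{DFS} and Schmidt \cite{Sch}. Savin-Yu \cite{SY2} then proved that $u\in W^{2,1+\eps}(\Omega)$ for some unspecified $\eps=\eps(d,\Lambda)>0$. Wang's examples \cite{W} force $\eps\to0$ as $\Lambda\to\infty$. Recently Lu-Yan-Yu-Zhou \cite{LYYZ} found the optimal interior exponent in the plane: there $D^2u$ is locally in weak $L^{(\Lambda+1)/(\Lambda-1)}$, and no better. Their proof uses the linear equation satisfied by the partial Legendre transform in two dimensions.

Our main result determines the exponent in the theorem of Savin-Yu up to an absolute factor, for all $d$ and $\Lambda$.

\begin{thm}\label{Result}
There are absolute constants $c_0>0$ and $\Lambda_0>1$ with the following property. Every Alexandrov solution to \eqref{BVP} satisfies
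$$\int_\Omega|D^2u|^{1+\eps}\le C$$
in each of the following cases:
\begin{enumerate}
\item $0<\eps<\frac{c_0}{\Lambda-1}$;
\item $d=2$, $\Lambda\ge\Lambda_0$ and $0<\eps<\frac{2}{\Lambda-1}$.
\end{enumerate}
Here $C$ depends only on $d$, $\Lambda$, $\eps$ and the inner and outer radii of $\Omega$ and $\Omega^*$.
\end{thm}

The proof combines two estimates. The first gives the exact interior range in all dimensions. For $d=2$ it is contained in \cite{LYYZ}.

\begin{thm}\label{Interior}
Let $U$ be a convex domain with $B_1\subset U\subset B_d$, and let $v$ be an Alexandrov solution to $1/\Lambda\le\det D^2v\le\Lambda$ in $U$ with $v=0$ on $\partial U$. Then for $U'\Subset U$ and $0<\eps<\frac2{\Lambda-1}$,
$$\int_{U'}|D^2v|^{1+\eps}\le C\big(d,\Lambda,\eps,\dist(U',\partial U)\big).$$
\end{thm}

The second is Caffarelli's boundary estimate with a dimension-free exponent.

\begin{thm}\label{Holder}
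There is an absolute constant $K_0$ such that solutions to \eqref{BVP} satisfy $[\nabla u]_{C^\alpha(\overline\Omega)}\le C$ with $\alpha=\frac1{1+K_0(\Lambda-1)}$. Here $C$ depends only on $d$, $\Lambda$ and the inner and outer radii of $\Omega$ and $\Omega^*$.
\end{thm}

Theorem \ref{Result}(2) and Theorem \ref{Interior} fail at $\eps=2/(\Lambda-1)$, and $c_0$ cannot exceed $2$; see Proposition \ref{Example}. We expect that one can take $c_0=2$, but we do not prove this. Up to the boundary, we reach the exact threshold only in case (2) and for boxes (Remark \ref{Boxes}). The weak-type endpoint for $d\ge3$ is also left open.

For Theorem \ref{Interior}, we deform the solution by a parabolic \MA equation whose speed makes $\int v_{11}^p\,\phi(\det D^2v)$ monotone. This is a nonlinear analogue of the Bellman function and heat flow method of Petermichl-Volberg \cite{PV}. For Theorem \ref{Holder}, we compare Gibbs measures built from $u$ and from its Legendre transform. The convexity of the domains enters this comparison through the sign of the flux of the radial vector fields, as in the monotonicity formula of Collins-Tong \cite{CT}. Finally we sum over maximal interior sections, following Savin \cite{S}.

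Section 2 collects facts about sections and log-concave measures. Theorems \ref{Interior}, \ref{Holder} and \ref{Result} are proved in Sections 3, 4 and 5 respectively. Section 6 contains the example at the critical exponent.

\section{Preliminaries}
The letter $K$, with or without a subscript, always denotes an \emph{absolute} constant. Outside Section 3, the constants $c$ and $C$ may depend on $d$, $\Lambda$, $\eps$ and the inner and outer radii of $\Omega$ and $\Omega^*$. For the interior theory we refer to \cite{F}.

\subsection{Reduction to smooth solutions.}
Let $u$ solve \eqref{BVP}. By \cite{C2}, $\nabla u$ is a homeomorphism from $\overline\Omega$ onto $\overline{\Omega^*}$, and the supremum of the tangent planes of $u$ is a $C^1$ extension of $u$ to $\R^d$. The Legendre transform $u^*$ solves \eqref{BVP} with the two domains exchanged and with right-hand side $1/f(\nabla u^*)$.

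We can approximate $f$ in $L^1$ by smooth functions with the same bounds and the same integral. Up to additive constants, the corresponding solutions converge uniformly to $u$. Hence we assume that $u$ and $f$ are smooth in $\Omega$.

\subsection{Sections.}
For $x,x_0\in\overline\Omega$, set
\begin{align*}
D(x,x_0)&=u(x)-u(x_0)-\nabla u(x_0)\cdot(x-x_0),\\
\psi(x,x_0)&=D(x,x_0)+D(x_0,x)=(x-x_0)\cdot(\nabla u(x)-\nabla u(x_0)).
\end{align*}
We work with the sections $S_h[u](x_0)=\{x\in\Omega: D(x,x_0)<h\}$. Caffarelli's theory \cite{C2,C3,JS} gives
$$S_{ch}[u^*](\nabla u(x_0))\subset\nabla u(S_h[u](x_0))\subset S_{Ch}[u^*](\nabla u(x_0))$$
for all $x_0\in\overline\Omega$ and $h>0$; see \cite[Proposition 2.3]{CT}. Equivalently,
\begin{equation}\label{Sym}
\psi(x,x_0)\le C\,D(x,x_0)\quad\text{for all }x,x_0\in\overline\Omega.
\end{equation}

\begin{lem}\label{Sections}
Let $y_0=\nabla u(x_0)$, $S=S_h[u](x_0)$ and $S^*=S_h[u^*](y_0)$. For $x,x'\in\overline S$ and $y\in \overline{S^*}\cup\nabla u(\overline S)$,
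$$\psi(x,x')\le Ch\quad\text{and}\quad|(x-x')\cdot(y-y_0)|\le Ch.$$
In particular, $D$ is a quasi-distance on $\overline\Omega$, and $|S||S^*|\le Ch^d$. If $S$ contains a ball of radius $r$, then $|y-y_0|\le Ch/r$.
\end{lem}

\begin{proof}
We may assume $u(x_0)=0$ and $y_0=0$. If $z$ is the midpoint of $x$ and $x'$, then $D(x,z)+D(x',z)=u(x)+u(x')-2u(z)\le2h$. By \eqref{Sym},
$$\tfrac12\psi(x,x')=\psi(x,z)+\psi(x',z)\le Ch.$$
Next, $y=\nabla u(x_1)$ with $u(x_1)\le Ch$. By the first bound at height $Ch$, the quantity $y\cdot(x-x_1)=u(x)-u(x_1)-D(x,x_1)$ is at most $Ch$ in absolute value. The same holds for $x'$, which gives the second bound. The volume estimate follows from it and John's lemma.
\end{proof}

\subsection{Entropy and log-concave variables.}
For probability measures $\mu,\nu$ we write $H(\mu|\nu)=\E_\mu\log\frac{d\mu}{d\nu}$. We use the entropy inequality and Pinsker's inequality,
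\begin{equation}\label{Ent}
\E_\mu g\le H(\mu|\nu)+\log\E_\nu e^g,\qquad\|\mu-\nu\|_{L^1}^2\le2H(\mu|\nu).
\end{equation}
If a real random variable $Y$ has a log-concave density under $P$, then
\begin{equation}\label{LC}
\E Y^2\le K(\E|Y|)^2,\qquad P(|Y|\le t\,\E|Y|)\le Kt,\qquad P(Y>\E Y)\ge1/e.
\end{equation}
These are the inequalities of Borell, Lata{\l}a and Gr\"unbaum; see \cite{La,LV}.

\begin{lem}\label{Tilt}
Let $Y$ have a log-concave density under $P$.
\begin{enumerate}
\item If $dP'=|Y|^kdP/\E|Y|^k$ with $0<k\le1$, then $H(P'|P)\le Kk^2$.
\item If $dP'=e^YdP/\E e^Y$ with $Y$ bounded, and $H=H(P'|P)$, then
$$1+H\le5\,\E e^{Y-\E Y}.$$
Moreover, every probability measure $Q$ satisfies
$$H(P'|Q)\ge\log(1+H)-\tfrac12H(Q|P)-K.$$
\end{enumerate}
\end{lem}

\begin{proof}
(1) Assume $\E|Y|=1$ and let $g(t)=\log\E|Y|^t$. By \eqref{LC}, for $t\in[0,1]$ we have $g''(t)\le\E(|Y|^t\log^2|Y|)/\E|Y|^t\le K$. Hence
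$$H(P'|P)=kg'(k)-g(k)=\int_0^ktg''(t)dt\le Kk^2.$$

(2) Assume $\E Y=0$, so that $E:=\E e^Y\ge1$. The function $g(t)=e^tP(Y>t)$ is log-concave on $[0,\infty)$, with $g(0)\ge1/e$ and $\int_0^\infty g\le E$. It crosses the exponential with the same initial value and the same integral at most once, from above. This gives $g(0)\int_0^\infty tg\le(\int_0^\infty g)^2$. Thus
$$H\le\frac{\E(Y_+e^Y)}E=\frac1E\int_0^\infty(1+t)g\,dt\le1+eE,$$
and the first claim follows.

Let $R=\log\frac{dP'}{dP}=Y-\log E$. Under $P'$ it has a log-concave density and mean $H$, and $\E_{P'}R_-=\E_P(R_-e^R)\le1$. By the second bound in \eqref{LC},
$$\E_{P'}\log(1+R_+)\ge\E_{P'}\log(1+|R|)-1\ge\log(1+H)-K.$$
By \eqref{Ent}, $\E_QR_+\le H(Q|P)+\log2$. Using \eqref{Ent} once more,
$$H(P'|Q)\ge\E_{P'}\log(1+R_+)-\log\E_Q(1+R_+)\ge\log(1+H)-K-\log(2+H(Q|P)).$$
We conclude with $\log(2+s)\le1+s/2$.
\end{proof}

\section{Estimates for normalized solutions}
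In this section we prove Theorem \ref{Interior}. We fix $1<p<\frac{\Lambda+1}{\Lambda-1}$ and a function $v_0$ satisfying the following {\bf assumptions}:
\begin{enumerate}
\item $v_0\ge0$ is smooth with $D^2v_0>0$ near the closure of the convex set $S=\{v_0<1\}$, and $v_0=1$ on $\partial S$;
\item $1/\Lambda\le\det D^2v_0\le\Lambda$ in $S$;
\item $\diam S\le M$, and $|\nabla v_0|\le M$ in $S$.
\end{enumerate}
Here \textit{universal} constants, including $c$ and $C$, depend only on $d$, $\Lambda$, $p$ and $M$.

The restriction on $p$ is used only in the following lemma.

\begin{lem}\label{Weight}
There are a compact interval $J\subset(0,\infty)$ containing $[1/\Lambda,\Lambda]$ in its interior, and a smooth function $\phi>0$ on $J$, such that $\phi''<0$ and $(s^p\phi)''<0$.
\end{lem}

\begin{proof}
Let $L=\frac{p+1}{p-1}>\Lambda$. Define $\phi_0(s)=(Ls-1)s^{-p}$ for $s\le1$ and $\phi_0(s)=L-s$ for $s\ge1$. This function is $C^2$, and it is positive on $(1/L,L)$. For $s\le1$, $s^p\phi_0$ is affine and $\phi_0''=p(p+1)s^{-p-2}(s-1)\le0$. For $s\ge1$, $\phi_0$ is affine and $(s^p\phi_0)''=p(p+1)s^{p-2}(1-s)\le0$. Take $J\subset(1/L,L)$, subtract a small multiple of $s^2$, and mollify.
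\end{proof}

Choose a smooth function $G$ on $(0,\infty)$ with $G'>0$ such that
$$G'=\phi^{\frac2{p-1}}\ \text{ on }J,$$
and such that $G$ and $\gamma(s):=sG'(s)$ are bounded. Fix a universal $N$ with $|G|+d\gamma\le N$.

\begin{lem}\label{Flow}
There is a smooth function $v$ on $\R^d\times[0,\infty)$ with $D^2v>0$,
$$v_t=G(\det D^2v),\quad\text{and}\quad v(\cdot,0)=v_0\ \text{ on }\overline S.$$
\end{lem}

\begin{proof}
We first extend $v_0$. Let $\chi$ be a cutoff equal to $1$ near $\overline S$ and supported where $v_0$ is smooth with $D^2v_0>0$. Let
$$q(x)=\int_{\mathbb S^{d-1}}\theta\big(e\cdot x-\max_{z\in\overline S}e\cdot z\big)de,$$
where $\theta$ is smooth, vanishes on $(-\infty,0]$, and has $\theta''>0$ on $(0,\infty)$. Then $q=0$ on $\overline S$ and $D^2q>0$ elsewhere.

If $\overline S\subset B_R$, then $\chi v_0+A_1q$ has positive Hessian on $\overline{B_{2R}}$ for large $A_1$. For large $A_2$, its regularized maximum with $A_2(|x|^2-2R^2)$ equals $v_0$ on $\overline S$ and equals this quadratic near $\partial B_{2R}$. Repeating the difference periodically, we obtain a smooth extension of $v_0$ with positive Hessian, of the form $A_2|x|^2$ plus a periodic function.

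Picard-Zhang \cite[Theorem 1]{PZ} proved that on a compact K\"ahler manifold $(X,\omega)$, the flow $\partial_t\varphi=F((\omega+i\partial\bar\partial\varphi)^d/\omega^d)$ has a smooth solution for all time. Here $F$ is any smooth function with $F'>0$, and the initial datum is any smooth function with $\omega+i\partial\bar\partial\varphi>0$. We apply this on a flat complex torus, with a datum depending only on the real parts of the coordinates. By uniqueness the solution has the same property, and this gives $v$.
\end{proof}

None of our estimates depends on the choice of the extension. We write
$$g=\det D^2v,\quad w=v_t=G(g),\quad a=v_{11},\quad\gamma=\gamma(g),\quad\mathcal P=\partial_t-\gamma v^{ij}\partial_{ij},$$
where $(v^{ij})$ is the inverse of $D^2v$. Then $\mathcal Pw=\mathcal Pv_1=0$ and $|\mathcal Pv|=|w-d\gamma|\le N$.

Gradients are measured with the inner product $\langle\alpha,\beta\rangle=v^{ij}\alpha_i\beta_j$, whose norm is denoted by $\|\cdot\|$. The component of $\alpha$ along the unit vector $\nabla v_1/\sqrt a$ is $\alpha_\parallel=\alpha_1/\sqrt a$, and $\alpha_\perp$ is the orthogonal part. Set
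$$\xi=\nabla\log a,\qquad\eta=\nabla\log g,$$
so that $\nabla w=\gamma\eta$. Differentiating $\log g$ twice gives
\begin{equation}\label{Bochner}
v^{ij}a_{ij}-(\log g)_{11}=v^{ik}v^{jl}v_{1ij}v_{1kl}\ge a\big(\xi_\parallel^2+2\|\xi_\perp\|^2\big).
\end{equation}
The inequality is immediate after a linear change of variables that preserves the direction $e_1$ and makes $D^2v=I$ at the point.

The next lemma localizes the flow and gives a Pogorelov-type estimate. The term $w^2$ in its test function is borrowed from \cite{PZ}.

\begin{lem}\label{Pog}
There are universal constants $\tau$ and $\beta$ such that, with $\rho=4\tau-v-Nt$, the following holds in $\{\rho>0,\ t\le1\}$:
$$x\in S,\qquad g\in J,\qquad|\nabla v|\le C,\qquad(t\rho)^\beta a\le C.$$
\end{lem}

\begin{proof}
\textit{Step 1: Localization.} The function $b=v+Nt$ satisfies $\mathcal Pb\ge0$ and $b\ge v(\cdot,0)\ge0$. In particular $b\ge1$ outside $S$. The maximum principle gives
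$$G(1/\Lambda)-2Nb\le w\le G(\Lambda)+2Nb\quad\text{in }S\times[0,\infty).$$
Hence $g\in J$ where $b<4\tau$, if $\tau<1/8$ is small. At such points $v_0<1/2$, so the distance to $\partial S$ is at least $1/(2M)$. Since $|v|\le1+N$ in $S\times[0,1]$, convexity gives the gradient bound.

\textit{Step 2: The second derivative.} In this region $c\le\gamma\le C$. Consider a maximum point of
$$\Phi=\log a+\beta\log(t\rho)+Aw^2+\tfrac12v_1^2.$$
Since $a_t=\gamma(\log g)_{11}+g\gamma'(g)\eta_1^2$, \eqref{Bochner} implies $\mathcal P\log a\le-\gamma\|\xi_\perp\|^2+C\|\nabla w\|^2$. Also
$$\mathcal Pw^2=-2\gamma\|\nabla w\|^2,\qquad\mathcal P\tfrac12v_1^2=-\gamma a,\qquad\mathcal P\log\rho\le\gamma\frac{v_1^2}{a\rho^2}+\gamma\|(\nabla\log\rho)_\perp\|^2.$$
At the maximum, $\beta(\nabla\log\rho)_\perp=-\xi_\perp-2Aw(\nabla w)_\perp$. Thus
$$\beta\|(\nabla\log\rho)_\perp\|^2\le\frac2\beta\|\xi_\perp\|^2+\frac{8A^2N^2}\beta\|\nabla w\|^2.$$
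Choosing $A$ large and then $\beta$ large, we get $0\le\mathcal P\Phi\le\frac\beta t+\frac{C}{a\rho^2}-\gamma a$. Hence $t\rho a\le C$ at that point, and $\Phi\le C$ everywhere.
\end{proof}

Let $\zeta=(2\tau+(N+1)t-v)_+$ and $t_0=\tau/(2N+1)$. For $t\le t_0$, on $\{\zeta>0\}$ we have $\rho\ge\tau$ and $\zeta_t-d\gamma\ge1$. The key estimate is the following.

\begin{lem}\label{Mono}
The function $I(t)=\int\zeta^{p+1}a^p\phi(g)\,dx$ satisfies $I'\ge-C$ on $[0,t_0]$.
\end{lem}

\begin{proof}
Put
$$W=\zeta^{p+1}a^p,\qquad\omega=(p+1)\nabla\log\zeta,\qquad\kappa=\frac{p(p-1)}{p+1},\qquad\Psi=\phi^{\frac{p+1}{p-1}}.$$
The functions $\phi,\Psi$ and their derivatives are evaluated at $g$. Our choice of $G$ gives
\begin{equation}\label{Choice}
g\Psi=\gamma\phi,\qquad\kappa g^2\Psi'=p\gamma g\phi'.
\end{equation}
We will use repeatedly that the cofactor matrix $gv^{ij}$ is divergence free.

\textit{Step 1: Differentiating $I$.} We have $a_t=w_{11}$ and $g_t=gv^{ij}w_{ij}$. After integrating by parts,
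\begin{equation}\label{E0}
\begin{aligned}
I'=\int(p+1)W\phi\frac{\zeta_t}\zeta-\int W\gamma\Big\{&p\phi\,\eta_\parallel\big(\omega_\parallel+(p-1)\xi_\parallel\big)\\
&+g\phi'\big(p\eta_\parallel^2+\langle\omega+p\xi,\eta\rangle\big)+g^2\phi''\|\eta\|^2\Big\}.
\end{aligned}
\end{equation}

\textit{Step 2: Two auxiliary relations.} Multiply \eqref{Bochner} by $\kappa Wg\Psi/a$, integrate by parts, and use \eqref{Choice}. This gives
\begin{equation}\label{E1}
\begin{aligned}
0\ge\int W\gamma\Big\{&\kappa\phi\big[\langle\omega+(p-1)\xi,\xi\rangle+\xi_\parallel^2+2\|\xi_\perp\|^2\\
&\quad-\eta_\parallel\big(\omega_\parallel+(p-1)\xi_\parallel+\eta_\parallel\big)\big]+pg\phi'\big[\langle\eta,\xi\rangle-\eta_\parallel^2\big]\Big\}.
\end{aligned}
\end{equation}
The vector field $\frac\kappa pW\Psi gv^{ij}\omega_j$ is $C^1$ with compact support, and
$$v^{ij}\partial_i\omega_j=-\frac{(p+1)d}\zeta-\frac{\|\omega\|^2}{p+1}.$$
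Integrating its divergence, we get
\begin{equation}\label{E2}
0=\int W\gamma\Big\{\kappa\phi\Big[\langle\xi,\omega\rangle+\frac{\|\omega\|^2}{p+1}-\frac{(p+1)d}{p\zeta}\Big]+g\phi'\langle\eta,\omega\rangle\Big\}.
\end{equation}

\textit{Step 3: Completing the squares.} Add \eqref{E0}, \eqref{E1} and \eqref{E2}. The terms containing $\phi'$ add up to $-2pg\phi'\eta_\parallel^2$. Using $\kappa(p+1)=p(p-1)$, we find
$$I'\ge\int(p+1)\frac{W\phi}\zeta\Big(\zeta_t-\frac\kappa pd\gamma\Big)+\int W\gamma\,\mathcal Q,$$
where
\begin{align*}
\mathcal Q={}&\kappa(p+1)\phi\Big\|\xi_\perp+\frac{\omega_\perp}{p+1}\Big\|^2+\kappa p\phi\Big(\xi_\parallel-\eta_\parallel+\frac{\omega_\parallel}p\Big)^2-g^2\phi''\|\eta_\perp\|^2\\
&-\big[p(p-1)\phi+2pg\phi'+g^2\phi''\big]\eta_\parallel^2-(p-\kappa)\phi\,\eta_\parallel\omega_\parallel-\frac{\kappa\phi}{p(p+1)}\omega_\parallel^2.
\end{align*}
The bracket equals $g^{2-p}(s^p\phi)''(g)\le-c$, and $\phi''<0$. Therefore $\mathcal Q\ge-C\omega_\parallel^2\ge-C/(a\zeta^2)$, where we used the gradient bound in Lemma \ref{Pog}. Since $\kappa<p$,
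$$I'\ge\int_S\big(c(a\zeta)^p-C(a\zeta)^{p-1}\big)\ge-C.$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{Interior}]
Let $p=1+\eps$. Lemmas \ref{Pog} and \ref{Mono} give $I(0)\le I(t_0)+C\le C$. The same argument applies to the other coordinate directions. Thus, under the assumptions of this section,
\begin{equation}\label{Local}
\int_{\{v_0<\tau\}}|D^2v_0|^p\le C.
\end{equation}

Now let $v$ be as in the theorem. After mollifying the right-hand side and solving the Dirichlet problem, we may assume that $v$ is smooth in $U$. By Caffarelli's strict convexity estimate \cite{F}, there is a controlled $h_0>0$ such that the sections of height $h_0$ at points $x_0\in U'$ stay at a controlled distance from $\partial U$. If $\ell$ is the tangent plane at $x_0$, then
$$v_0(x)=h_0^{-1}(v-\ell)(x_0+\sqrt{h_0}\,x)$$
satisfies our assumptions with a controlled $M$, and $B_{\tau/M}\subset\{v_0<\tau\}$. The theorem follows from \eqref{Local} by covering $U'$ with balls.
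\end{proof}

\section{The size of the sections}
We return to the solution $u$ of \eqref{BVP}. The goal of this section is the following bound, which holds whether or not the section meets the boundary.

\begin{prop}\label{Radius}
There are absolute constants $K_0,K_1\ge2$ with the following property. For $x_0\in\Omega$ and $0<h\le1$, the inner radii $r$ of $S_h[u](x_0)$ and $r^*$ of $S_h[u^*](\nabla u(x_0))$ satisfy
\begin{align}
r,\ r^*&\ge ch^{1-\delta},&\delta&=\frac1{2+K_0(\Lambda-1)},\label{R1}\\
rr^*&\ge ch^{2-2\delta_1},&\delta_1&=\frac1{K_1\Lambda^{3/4}}.\label{R2}
\end{align}
\end{prop}

We normalize so that $x_0=0$, $\nabla u(0)=0$ and $u(0)=0$, and we identify $x\in\Omega$ with $y=\nabla u(x)\in\Omega^*$. Then $u,u^*\ge0$ and $u+u^*=x\cdot y$. Define
$$Z=\int_\Omega e^{-u/h}dx,\qquad Z^*=\int_{\Omega^*}e^{-u^*/h}dy,\qquad X=\frac{u-u^*}h,$$
and the probability measures $dP=Z^{-1}e^{-u/h}dx$ and $dQ=(Z^*)^{-1}e^{-u^*/h}dy$. Since $dy=f\,dx$, every probability measure $\mu$ of finite entropy satisfies
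\begin{equation}\label{X}
\E_\mu X=H(\mu|P)-H(\mu|Q)-\E_\mu\log f+\log(Z^*/Z).
\end{equation}

Fix a unit vector $e$. Let $\sigma=e\cdot x$, and let $\rho(h)$ be the width of $S_h=S_h[u](0)$ in the direction $e$. By Pr\'ekopa's theorem, $\sigma$ has a log-concave density under $P$. Convexity gives $S_{th}\subset tS_h$ for $t\ge1$. Hence $Z\le C|S_h|$, $\E_Pe^{u/(2h)}\le2^d$, and $|\sigma|\le\rho(h)(1+u/h)$. Together with Lemma \ref{Sections}, this shows that
\begin{equation}\label{Upper}
ZZ^*\le Ch^d,\qquad\E_Pe^{|\sigma|/(2\rho(h))}\le C.
\end{equation}
At $h=1$ we have $Z,Z^*\ge c$ and $dP\ge c\,dx$ on $\Omega$.

For a weight $\varphi(x)$, let $Z_\varphi=\int_\Omega\varphi e^{-u/h}dx$ and $dP_\varphi=Z_\varphi^{-1}\varphi e^{-u/h}dx$. We will use $\varphi=|\sigma|^k$ and $\varphi=e^{\theta\sigma}$.

\begin{lem}\label{Radial}
For these weights,
\begin{align}
2h\,\partial_h\log Z_\varphi&\le d+\E_{P_\varphi}\big[x\cdot\nabla\log\varphi+X\big],\label{D1}\\
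2h\,\partial_h\log Z^*&\le d-\E_QX\le d+\log\Lambda-\log(Z^*/Z)-H(Q|P).\label{D2}
\end{align}
\end{lem}

\begin{proof}
The left-hand side of \eqref{D1} equals $\E_{P_\varphi}[2u/h]=\E_{P_\varphi}[x\cdot\nabla u/h+X]$. Since $x\cdot\nu\ge0$ on $\partial\Omega$, we have $\int_\Omega\operatorname{div}(x\varphi e^{-u/h})\ge0$, which gives \eqref{D1}. The same argument for $u^*$ with $\varphi=1$, followed by \eqref{X}, gives \eqref{D2}.
\end{proof}

Power weights give the right bound when $\Lambda$ is close to $1$.

\begin{lem}\label{Small}
If $\log\Lambda\le1$, then $\rho(h)\ge ch^{\frac12+K\log\Lambda}$ for $0<h\le1$.
\end{lem}

\begin{proof}
Let $k=\log\Lambda$ and $\varphi=|\sigma|^k$. By Lemma \ref{Radial} and \eqref{X},
$$2h\,\partial_h\log(Z_\varphi Z^*)\le2d+k+H(P_\varphi|P)-H(P_\varphi|Q)+\big(\E_Q\log f-\E_{P_\varphi}\log f\big).$$
By Pinsker's inequality, the last term is at most $k\sqrt{2H(P_\varphi|Q)}\le H(P_\varphi|Q)+k^2/2$. By Lemma \ref{Tilt}(1), the right-hand side is then at most $2d+k+2Kk^2$. Integrating from $h$ to $1$ gives $Z_\varphi Z^*\ge ch^{d+k/2+Kk^2}$. On the other hand, \eqref{Upper} gives $Z_\varphi Z^*\le Ch^d\rho(h)^k$.
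\end{proof}

For large $\Lambda$ we use two exponential weights, balanced so that the mean of $\sigma$ drops out. Let $\Gamma(\theta)=\log\E_Pe^{\theta\sigma}$. For $m\ge1$, define
$$V(h)=\inf_{\vartheta>0,\ 0<\lambda<1}\Big\{\lambda\Gamma\Big(\frac\vartheta\lambda\Big)+(1-\lambda)\Gamma\Big(\frac{-\vartheta}{1-\lambda}\Big)-m\log\vartheta\Big\}.$$

\begin{lem}\label{Large}
The function $V$ is smooth. It satisfies $V(1)\ge-C$ and $V(h)\le m\log\rho(h)+C$, where $C$ may also depend on $m$. Moreover,
\begin{equation}\label{D3}
2h\,\partial_h(V+\log Z)\le d+2m-2\log m+\log\Lambda+\log\frac{Z^*}Z+\frac12H(Q|P)+K.
\end{equation}
\end{lem}

\begin{proof}
\textit{Step 1: The minimizer.} Write $\lambda_+=\lambda$, $\lambda_-=1-\lambda$ and $\theta_\pm=\pm\vartheta/\lambda_\pm$. Let $P_\pm$ be the measures $P_\varphi$ with $\varphi=e^{\theta_\pm\sigma}$. Then
$$\sum\lambda_\pm\theta_\pm=0,\qquad H(P_\pm|P)=\theta_\pm\Gamma'(\theta_\pm)-\Gamma(\theta_\pm).$$

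Let $z$ be the center of an inner ball of $\Omega$. For $h=1$ we have $\Gamma(\theta)\ge\theta\,e\cdot z+c|\theta|-C$. Thus the expression in braces is at least $2c\vartheta-m\log\vartheta-C$, and $V(1)\ge-C$. For any other fixed $h$, the same lower bound holds with constants depending on $h$.

The $\lambda$-derivative of the expression in braces is $H(P_-|P)-H(P_+|P)$. It tends to $-\infty$ as $\lambda\to0$ and to $+\infty$ as $\lambda\to1$, locally uniformly in $\vartheta$. Since $\Gamma''>0$, the Hessian in $(\vartheta,\lambda)$ is positive definite. Hence the infimum is attained at a unique point, which depends smoothly on $h$. At this point,
$$H(P_+|P)=H(P_-|P)=:H,\qquad\sum\lambda_\pm\theta_\pm\E_{P_\pm}\sigma=m.$$
The upper bound on $V(h)$ follows from \eqref{Upper} by testing with $\lambda=1/2$ and $\vartheta=1/(4\rho(h))$.

\textit{Step 2: A bound on $H$.} By Lemma \ref{Tilt}(2),
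$$m-H=\sum\lambda_\pm\Gamma(\theta_\pm)=\sum\lambda_\pm\log\E_Pe^{\theta_\pm(\sigma-\E_P\sigma)}\ge\log(1+H)-\log5.$$
Treating the cases $H\ge m/2$ and $H<m/2$ separately, we deduce
\begin{equation}\label{HB}
H-\log(1+H)\le m-2\log m+K.
\end{equation}

\textit{Step 3: Proof of \eqref{D3}.} We have $V+\log Z=\sum\lambda_\pm\log Z_{e^{\theta_\pm\sigma}}-m\log\vartheta$. At the minimizer we may differentiate in $h$ with $\vartheta$ and $\lambda$ frozen. Thus \eqref{D1} gives
$$2h\,\partial_h(V+\log Z)\le d+m+\sum\lambda_\pm\E_{P_\pm}X.$$
By \eqref{X} and Lemma \ref{Tilt}(2),
$$\E_{P_\pm}X\le H-\log(1+H)+\tfrac12H(Q|P)+\log\Lambda+\log(Z^*/Z)+K.$$
Together with \eqref{HB}, this proves \eqref{D3}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Radius}]
The inner radius of a convex set is comparable to its least width, so it suffices to bound widths. The sum of \eqref{D2} and \eqref{D3} gives
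$$2h\,\partial_h\big(V+\log(ZZ^*)\big)\le2d+2m-2\log(m/\Lambda)+K.$$
Take $m=K_2\Lambda$ with $K_2$ so large that the right-hand side is at most $2(d+m-1)$. Integrating from $h$ to $1$ and using \eqref{Upper}, we get $V(h)\ge(m-1)\log h-C$. Therefore
$$\rho(h)\ge ch^{1-\frac1{K_2\Lambda}}.$$
For $K_0$ large, this gives \eqref{R1} when $\Lambda-1$ exceeds a small absolute constant. Lemma \ref{Small} gives \eqref{R1} in the remaining range. The bound on $r^*$ follows by symmetry.

For \eqref{R2}, define $\rho^*$ and $V^*$ in the same way from $u^*$ and any unit vector $e^*$. Then \eqref{D2} and \eqref{D3} also hold with $(P,Z,V)$ and $(Q,Z^*,V^*)$ exchanged. Add the two versions of \eqref{D3} and one half of each version of \eqref{D2}. The entropies and the terms $\log(Z^*/Z)$ cancel, and we obtain
$$2h\,\partial_h\big(V+V^*+\tfrac32\log(ZZ^*)\big)\le3d+4m-4\log m+3\log\Lambda+K.$$
For $m=K_1\Lambda^{3/4}$ with $K_1$ large, the right-hand side is at most $3d+4m-4$. Integrating as before, we get $(\rho\rho^*)^m\ge ch^{2m-2}$.
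\end{proof}

\begin{proof}[Proof of Theorem \ref{Holder}]
Apply Lemma \ref{Sections} and \eqref{R1} at height $h=D(x',x)$, and then do the same for $u^*$. This gives
\begin{equation}\label{TwoPoint}
|x-x'|+|\nabla u(x)-\nabla u(x')|\le C\psi(x,x')^\delta\quad\text{for }x,x'\in\Omega.
\end{equation}
The bound is trivial when $\psi\ge1$. Since $\psi(x,x')\le|x-x'||\nabla u(x)-\nabla u(x')|$, the theorem follows with $\alpha=\delta/(1-\delta)$.
\end{proof}

\section{Proof of Theorem \ref{Result}}
For $x\in\Omega$, let
$$\bar h(x)=\min_{z\in\partial\Omega}D(z,x)$$
be the height of the maximal interior section at $x$. We have $\bar h\le C$, and $|S_{\bar h(x)}[u](x)|$ is comparable to $\bar h(x)^{d/2}$ by \cite{F}. We first reduce the theorem to a weighted estimate for $\Delta u$.

\begin{lem}\label{Cover}
Let $0<\eps<\frac2{\Lambda-1}$ and $0<\delta'\le\frac12$. Suppose that $S_{\bar h(x)}[u](x)$ has inner radius at least $c\,\bar h(x)^{1-\delta'}$ for each $x\in\Omega$. Then
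$$\int_\Omega|D^2u|^{1+\eps}\le C\int_\Omega\bar h^{-\eps(1-2\delta')}\Delta u.$$
\end{lem}

\begin{proof}
\textit{Step 1: Covering.} Since $D$ is a quasi-distance, Vitali's lemma gives a constant $\eta\ge c$ and points $x_j$ with the following properties, where $h_j=\bar h(x_j)$. The sections $S_{h_j/2}[u](x_j)$ cover $\Omega$, and the smaller sections $T_j=S_{\eta h_j}[u](x_j)$ are disjoint. The quasi-triangle inequality gives $\bar h\le Ch_j$ on $T_j$.

\textit{Step 2: Estimates in each section.} Let $r_j$ be the inner radius of $S_j=S_{h_j}[u](x_j)$. The affine map that normalizes $S_j$ has linear part of norm at most $C/r_j$. By Alexandrov's estimate, the image of $S_{h_j/2}[u](x_j)$ stays at a distance $c$ from the boundary of the image of $S_j$. Rescaling Theorem \ref{Interior} thus gives
\begin{equation}\label{Each}
\int_{S_{h_j/2}[u](x_j)}|D^2u|^{1+\eps}\le C(h_j/r_j^2)^{1+\eps}|S_j|.
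\end{equation}
On $\partial T_j$, the vector $\nabla u-\nabla u(x_j)$ is parallel to the outer normal $\nu$, and its length is at least $\eta h_j/((x-x_j)\cdot\nu)$. By the divergence theorem and the Cauchy-Schwarz inequality,
$$\int_{T_j}\Delta u\ge\eta h_j\frac{|\partial T_j|^2}{d\,|T_j|}\ge c\,\frac{h_j}{r_j^2}|S_j|.$$
Here we used $|T_j|\le r_j|\partial T_j|$ and $|T_j|\ge\eta^d|S_j|$.

Hence the right-hand side of \eqref{Each} is at most $C(h_j/r_j^2)^\eps\int_{T_j}\Delta u$. Since $h_j/r_j^2\le Ch_j^{-(1-2\delta')}$, it remains to sum over $j$.
\end{proof}

To estimate $\Delta u$ near the boundary we use the injective map $x\mapsto x+\nabla u(x)$. Its Jacobian is $\det(I+D^2u)\ge\Delta u$. In particular, $\int_\Omega\Delta u\le|\Omega+\Omega^*|\le C$.

\begin{lem}\label{Layer}
With $\delta$ as in \eqref{R1}, we have $\int_{\{\bar h<h\}}\Delta u\le Ch^{\delta/2}$ for all $h>0$.
\end{lem}

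\begin{proof}
\textit{Step 1: Euclidean layers.} Let $\Omega_s=\{x\in\Omega:\dist(x,\partial\Omega)\ge s\}$ and $v=u+|x|^2/2$. We claim that
\begin{equation}\label{Euclid}
|\nabla v(\Omega\setminus\Omega_s)|\le Cs^\delta.
\end{equation}
We may assume that $s$ is small. The convex function $q=\dist(\cdot,\Omega_s)$ is at most $Cs$ on $\Omega$.

Given $x\in\Omega\setminus\Omega_s$, let $x'$ minimize $z\mapsto v(z)-\nabla v(x)\cdot z$ over $\Omega_s$. Then $x'\in\partial\Omega_s$, and $n=\nabla v(x)-\nabla v(x')$ is an outer normal to $\Omega_s$ at $x'$. Thus
$$\psi(x,x')\le n\cdot(x-x')\le C|n|s.$$
By \eqref{TwoPoint}, $|n|\le C(|n|s)^\delta$, so $|n|\le t:=Cs^\delta\le1$. This means that $\nabla v(x)\in\partial(v+tq)(x')$. Writing $\mathcal M$ for the \MA measure, we conclude that
$$|\nabla v(\Omega\setminus\Omega_s)|\le\mathcal M[v+tq](\partial\Omega_s).$$

For matrices $A,B\ge0$, the polynomial $t\mapsto\det(A+tB)$ has nonnegative coefficients. Hence $\det(A+tB)\le\det A+t\det(A+B)$ for $t\in[0,1]$. By mollification, $\mathcal M[v+tq]\le\mathcal M[v]+t\mathcal M[v+q]$ as measures. Now $\mathcal M[v](\partial\Omega_s)=0$ and $\mathcal M[v+q](\Omega)\le C$, which proves \eqref{Euclid}.

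Since $x+\nabla u(x)=y+\nabla u^*(y)$ for $y=\nabla u(x)$, applying \eqref{Euclid} to both $u$ and $u^*$ gives
\begin{equation}\label{Both}
\int_{\{\dist(x,\partial\Omega)<s\}\cup\{\dist(\nabla u(x),\partial\Omega^*)<s\}}\Delta u\le Cs^\delta.
\end{equation}

\textit{Step 2: Comparison with $\bar h$.} Let $z\in\partial\Omega$ realize $\bar h(x)$, and put $n=\nabla u(z)-\nabla u(x)$. The section of the $C^1$ extension of $u$ at $x$ of height $\bar h(x)$ lies in $\Omega$, and its boundary is $C^1$ at $z$ with outer normal $n$. So $n$ is an outer normal to $\Omega$ at $z$, and $n\cdot(z-x)\ge|n|\dist(x,\partial\Omega)$. As $\nabla u(z)\in\partial\Omega^*$, \eqref{Sym} yields
$$\dist(x,\partial\Omega)\,\dist(\nabla u(x),\partial\Omega^*)\le\psi(z,x)\le C\bar h(x).$$
The lemma follows from \eqref{Both} with $s=C\sqrt h$.
\end{proof}

In the plane, \eqref{R2} gives a better result for large $\Lambda$.

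\begin{lem}\label{Plane}
Let $d=2$, and let $\delta_1$ be as in \eqref{R2}. Then $S_{\bar h(x)}[u](x)$ has inner radius at least $c\,\bar h(x)^{1-\delta_1}$, and $\int_{\{\bar h<h\}}\Delta u\le Ch^{\delta_1}$ for all $h>0$.
\end{lem}

\begin{proof}
Let $\bar h=\bar h(x)$. The case $\bar h>1$ is covered by \eqref{R1} at height $1$, so assume $\bar h\le1$. Let $r,r^*$ be as in Proposition \ref{Radius} at height $\bar h$, and let $R$ be the diameter of $S_{\bar h}[u](x)$. The area of this section is comparable both to $Rr$ and to $\bar h$. By Lemma \ref{Sections}, $r^*\le C\bar h/R\le Cr$. Now \eqref{R2} gives $r\ge c\bar h^{1-\delta_1}$.

If $z\in\partial\Omega$ realizes $\bar h(x)$, then Lemma \ref{Sections} gives
$$|z-x|+|\nabla u(z)-\nabla u(x)|\le R+C\bar h/r\le C\bar h^{\delta_1}.$$
So $x\mapsto x+\nabla u(x)$ sends $\{\bar h<h\}$ into the $Ch^{\delta_1}$-neighborhood of the curve $\{z+\nabla u(z):z\in\partial\Omega\}$. Since $\nabla u:\partial\Omega\to\partial\Omega^*$ is a homeomorphism, the length of this curve is at most the sum of the two perimeters. For $h\le1$ the neighborhood therefore has area at most $Ch^{\delta_1}$. For $h>1$ the bound is trivial.
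\end{proof}

\begin{proof}[Proof of Theorem \ref{Result}]
Let $c_0=1/(2K_0)$ and $\eps<c_0/(\Lambda-1)$. By \eqref{R1}, Lemma \ref{Cover} applies with $\delta'=\delta$. Splitting $\Omega$ into dyadic levels of $\bar h$ and using Lemma \ref{Layer}, we get
$$\int_\Omega|D^2u|^{1+\eps}\le C\sum_{k\ge0}2^{k\left(\eps(1-2\delta)-\delta/2\right)}.$$
Since $1-2\delta=K_0(\Lambda-1)\delta$, the series converges. This proves case (1).

For case (2), choose $\Lambda_0$ so that $\frac2{\Lambda-1}\le\delta_1=\frac1{K_1\Lambda^{3/4}}$ for all $\Lambda\ge\Lambda_0$. Lemmas \ref{Cover} and \ref{Plane} bound the integral by $C\sum_k2^{k(\eps(1-2\delta_1)-\delta_1)}$, which is finite for $\eps\le\delta_1$.
\end{proof}

\begin{rem}
The last series also converges at $\eps=\frac2{\Lambda-1}$. We can therefore use the weak-type estimate \cite[Theorem 1.1]{LYYZ} in place of \eqref{Each}. This shows that in case (2), $D^2u$ belongs to weak $L^{(\Lambda+1)/(\Lambda-1)}(\Omega)$.
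\end{rem}

\begin{rem}\label{Boxes}
If $\Omega=\prod(0,a_i)$ and $\Omega^*=\prod(0,b_i)$, then $u\in W^{2,1+\eps}(\Omega)$ for all $\eps<\frac2{\Lambda-1}$, with no restriction on $d$ or $\Lambda$. Indeed, extend $f$ evenly to $\prod(-a_i,a_i)$ and take $\prod(-b_i,b_i)$ as the target. By uniqueness, the new solution is even in each variable, and it extends $u$ up to a constant. Theorem \ref{Interior} then applies near each point of $\prod[0,a_i)$. We repeat this at the other vertices.
\end{rem}

\section{An example at the critical exponent}
A planar example with precise tails was constructed in \cite[Theorem 1.2]{LYYZ} from staircase laminates, in the spirit of \cite{AFS}. For completeness we give a short argument, based on the same mechanism, for the statement that we need.

\begin{prop}\label{Example}
Let $d\ge2$, $\Lambda>1$ and $p=1+\frac2{\Lambda-1}$. For every bounded convex domain $\Omega$, there is a solution to \eqref{BVP} with $\Omega^*=\Omega$ that equals $|x|^2/2$ near $\partial\Omega$ and is not in $W^{2,p}_{loc}(\Omega)$.
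\end{prop}

\begin{proof}
\textit{Step 1: A concave envelope.} Let $\mathcal U$ be the open set of positive definite matrices with determinant in $(1/\Lambda,\Lambda)$. For $A\in\mathcal U$ and a bounded convex domain $O$, put
$$F(A)=\sup\Big\{\frac1{|O|}\int_O(A+D^2\varphi)_{11}^p:\ \varphi\in C_c^\infty(O),\ A+D^2\varphi\in\mathcal U\Big\}.$$
This does not depend on $O$, since disjoint rescaled copies of $O$ fill any bounded open set up to an arbitrarily small measure.

The function $F$ is concave on each segment $[A_0,A_1]\subset\mathcal U$ parallel to some $e_j\otimes e_j$. To see this, let $A=(1-t)A_0+tA_1$ and take $\varphi=k^{-2}\chi(x)q(kx_j)$. Here $\chi$ is a cutoff with values in $[0,1]$ that equals $1$ on most of $O$. The function $q$ is smooth and periodic, and $A+q''e_j\otimes e_j$ stays in $[A_0,A_1]$ and equals one of the endpoints on most of a period. For large $k$ we have $A+D^2\varphi\in\mathcal U$. This matrix equals $A_0$ and $A_1$ on open sets of relative measure close to $1-t$ and $t$. Inserting competitors for $F(A_0)$ and $F(A_1)$ into these sets gives the concavity.

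\textit{Step 2: $F(I)=\infty$.} The changes of variables $(x_1,x_2)\mapsto(tx_1,x_2/t)$ show that $F(\operatorname{diag}(a,b,1,\dots,1))=a^p\phi(ab)$ for some function $\phi\ge1$. By Step 1, both $\phi$ and $s^p\phi$ are concave on $(1/\Lambda,\Lambda)$. Suppose $\phi(1)<\infty$. Then the right derivatives at $1$ satisfy
$$\phi'(1)\ge-\frac{\phi(1)-1}{\Lambda-1},\qquad p\phi(1)+\phi'(1)\le\frac{\phi(1)}{1-1/\Lambda}.$$
These give $p\phi(1)\le p\phi(1)-\frac1{\Lambda-1}$, a contradiction.

\textit{Step 3: Gluing.} Take disjoint balls $O_k\Subset\Omega$ that shrink to a point of $\Omega$. By Step 2 there are $\varphi_k\in C_c^\infty(O_k)$ with $I+D^2\varphi_k\in\mathcal U$ and $\int_{O_k}(I+D^2\varphi_k)_{11}^p\ge1$. The gradient of the convex function $|x|^2/2+\varphi_k$ maps $O_k$ onto itself, so $|\nabla\varphi_k|\le\diam O_k$. Hence $u=|x|^2/2+\sum\varphi_k$ converges in $C^1$, and $\nabla u(\Omega)=\Omega$. The partial sums are convex with Hessians in $\mathcal U$. Thus $u$ is an Alexandrov solution to \eqref{BVP}, and $u_{11}\notin L^p_{loc}(\Omega)$.
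\end{proof}

\end{document}
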